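\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\A{\mathbb A}\def\P{\mathbb P}
\def\O{\mathcal O}\def\B{\mathcal B}
\def\SL{\mathrm{SL}}\def\SO{\mathrm{SO}}\def\PGL{\mathrm{PGL}}
\def\Sel{\mathrm{Sel}}\def\Vol{\mathrm{Vol}}\def\Ht{\mathrm{ht}}
\def\End{\mathrm{End}}\def\Disc{\mathrm{Disc}}\def\Orb{\mathrm{Orb}}
\def\lsim{\lessapprox}

\title{The average rank of elliptic curves ordered by\\ the height of the $j$-invariant is bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove unconditionally that twist-minimal elliptic curves over $\Q$, ordered by the Weil height of the $j$-invariant, have bounded average rank. We prove the same for the fibres of every elliptic surface over $\P^1_\Q$ whose geometric mod-$2$ monodromy is $S_3$ and is ramified at three points. This includes every universal curve over the $j$-line. In each case, the proportion of curves with $2$-Selmer rank at least $r$ decays exponentially in $r$. The proof combines geometry-of-numbers methods with the effective equidistribution theorem of Einsiedler--Margulis--Venkatesh.
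\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Elliptic curves over $\Q$ are expected to have small rank on average in any natural ordering. For the ordering by naive height, Brumer~\cite{Bru} bounded the average rank assuming the generalised Riemann hypothesis and the Birch--Swinnerton-Dyer conjecture, and Bhargava--Shankar~\cite{BS} did so unconditionally by counting binary quartic forms. Their method has since been applied to curves with marked points by Bhargava--Ho~\cite{BH}, to certain families ordered by conductor by Shankar--Shankar--Wang~\cite{SSW}, and to curves ordered by the size of their coefficients by Janbazi~\cite{Jan}. In all of these works, at least two coefficients of a Weierstrass equation vary independently.

Much less is known about one-parameter families. Silverman~\cite{Sil1} conjectured that almost every fibre of an elliptic surface has rank at most one more than the generic rank, but for a general surface it is not known that the average rank is even finite. Fouvry--Pomyka{\l}a~\cite{FP}, Michel~\cite{Mic} and Silverman~\cite{Sil2} obtained bounds under the same two conjectures as Brumer. Unconditional bounds are known for various isotrivial families; see, e.g., Ruth~\cite{Ruth}, Alp\"oge~\cite{Alp} and Koymans--Pagano--Sofos~\cite{KPS}. See also the recent work of Koymans--Smith~\cite{KS}, which relates the boundedness of Selmer moments in a fibration to Tamagawa ratios.

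In this paper, we treat the most basic non-isotrivial family, the $j$-line itself, for which we know of no earlier unconditional bound.

\subsection{Results on twist-minimal curves}

For $t=a/b$ in lowest terms with $b>0$, put $\Ht(t)=\max\{|a|,b\}$. An elliptic curve over $\Q$ with $j\neq0,1728$ is \emph{twist-minimal} if its minimal discriminant has the least absolute value among all curves over $\Q$ with the same $j$-invariant.

\begin{thm}\label{first}
When twist-minimal elliptic curves $E/\Q$ are ordered by $\Ht(j(E))$, their average rank is bounded. More precisely, there is $c>0$ such that, among those with $\Ht(j(E))\le X$, the proportion with $\dim\Sel_2(E)\ge r$ is $O(e^{-cr})$, uniformly in $r$ and $X$.
\end{thm}

This family is very thin. It has about $X^2$ members, of naive height about $X^6$, and there are about $X^5$ curves of that height. Its members also have additive reduction at most primes dividing the numerators of $j$ and $j-1728$.

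\subsection{Results on more general elliptic surfaces}

Call an elliptic curve $E/\Q(t)$ a \emph{three-point family} if $\overline\Q(t)(E[2])$ is an $S_3$-extension of $\overline\Q(t)$ ramified at exactly three points. Equivalently, the associated surface has exactly two geometric fibres of type $\mathrm{III}$, $\mathrm{III}^*$, $\mathrm I_{2n+1}$ or $\mathrm I^*_{2n+1}$, and exactly one of type $\mathrm{II}$, $\mathrm{IV}$, $\mathrm{IV}^*$ or $\mathrm{II}^*$. It may have any number of fibres of types $\mathrm I_{2n}$ and $\mathrm I_{2n}^*$.

\begin{thm}\label{second}
Let $E$ be a three-point family. There is $c>0$ such that, for all $r,X\ge1$,
\[
\#\{t\in\Q:\ \Ht(t)\le X,\ E_t\text{ is smooth},\ \dim\Sel_2(E_t)\ge r\}\ll_E e^{-cr}X^2.
\]
In particular, every moment of the rank of $E_t(\Q)$ is bounded.
\end{thm}

Every $E$ with $j(E)=t$ is a three-point family. So is the Jacobian of $y^2=d(t)(x-s(t))(x^3+Ax+t)$, for any $A\in\Q^\times$ and $d,s\in\Q(t)$ with $d\ne0$. Thus Theorem~\ref{second} covers elliptic K3 surfaces, surfaces of Kodaira dimension one, and $j$-maps of arbitrarily large degree. Our method gives neither a numerical bound for the average rank nor the average size of the Selmer group.

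\subsection{Discussion of the proof}

After a change of parameter, $E_t[2]$ is the Galois module attached to $x^3+Ax+t$. Its cohomology classes correspond to orbits of forms $H$ of $\PGL_2$ on an affine quadric in five variables (\S\ref{sec-param}). This quadric is a symmetric variety for a larger group $G$, a form of $\SO_5$. For a fixed denominator $b$ of $t$, Bhargava's averaging method~\cite{Bha} expresses the number of orbits as an integral over $H(\Q)\backslash H(\A)$ of a lattice-point count. As in Shankar--Siad--Swaminathan~\cite{SSS}, we evaluate the integral by dynamics in the main body and by elementary counting in the cusp.

There are three difficulties. First, the lattice typically has only $O(1)$ points in the relevant region, so no asymptotic formula holds for an individual lattice. However, as $b$ grows, the lattices equidistribute in a quotient of $G$. Since $G$ varies, we need a rate that is uniform in $G$, which we deduce in \S\ref{sec-equi} from~\cite{EMV}.

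Second, the count is an unbounded function of the lattice. As in Eskin--Margulis--Mozes~\cite{EMM}, lattices with short vectors must be treated separately. We do so in \S\ref{sec-cusp}, on average over $b$.

Third, Selmer elements may ramify at the primes where $t$ meets a singular fibre. We count with the correct local conditions at the small primes of this kind (\S\ref{sec-count}), and we lose at most two dimensions at each large one (\S\ref{sec-proofs}). This idea is taken from Koymans--Pagano--Sofos~\cite{KPS}, who adapted it from work of Erd\H os and Nair--Tenenbaum on multiplicative functions.

\section{Orbit parametrisations}\label{sec-param}

In this section, we normalise the family, recall a parametrisation of cohomology classes, and describe the local conditions. Throughout the paper, implied constants may depend on $E$, and $C$ denotes a constant depending only on $E$ whose value may change from line to line.

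\subsection{Normalising the family}

Let $E$ be a three-point family. The three inertia generators generate $S_3$ and have product $1$, so they are two transpositions and a $3$-cycle. The triple cover of $\P^1$ defined by the $2$-division cubic therefore has genus $0$, and its unique totally ramified point is rational. Move this point and its image to infinity. After affine changes of coordinates, the cover becomes $t=-x^3-Ax$ with $A\in\Z\smallsetminus\{0\}$. These substitutions change $\Ht(t)$ by a bounded factor. Put
\[
f_t(x)=x^3+Ax+t.
\]
Write $E\colon y^2=g_t(x)$, with $g_t\in\Z[t][x]$ a monic cubic. If $\theta$ is a root of $f_t$, then $g_t$ has a root in $\Q(\theta)$ that is integral over $\Q[t]$. This root is $e(\theta)$ for some $e\in\Q[x]$.

Fix a separable $P\in\Z[t]$ such that $4A^3+27t^2$ divides $P$ and $\Disc(g_t)$ divides a power of $P$ in $\Q[t]$. Fix a finite set $S$ of primes, containing those dividing $6A$, such that for $p\notin S$ these divisibilities hold in $\Z_p[t]$, we have $e\in\Z_p[x]$, and the leading coefficient and discriminant of $P$ are $p$-adic units. We take $S$ to contain all primes up to a sufficiently large constant. Let $\varrho(n)$ be the number of roots of $P$ modulo $n$.

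\subsection{Self-adjoint operators}

Let $k$ be a field of characteristic $0$, let $t\in k$ with $f_t$ separable, and write $k[\theta]=k[x]/(f_t)$. Let $M_t$ be the kernel of the norm $\mathrm{Res}_{k[\theta]/k}\mu_2\to\mu_2$. Then $H^1(k,M_t)$ is the group of classes of square norm in $k[\theta]^\times/k[\theta]^{\times2}$. If $P(t)\ne0$, then $M_t$ is the $2$-torsion of each twist $E_t^d\colon dy^2=g_t(x)$. The Kummer map sends a point $(x,y)$ with $y\neq0$ to $d(x-e(\theta))$.

By a \emph{ternary space} we mean a three-dimensional quadratic space $W$ of determinant $-1$ modulo squares. Let $V$ be the space of self-adjoint operators on $W$ of trace zero, and write the characteristic polynomial of $T\in V$ as $x^3+q(T)x+t(T)$. Put
\[
H=\SO(W),\qquad G=\SO(V,q),\qquad Z=\{T\in V:q(T)=A\}.
\]
Conjugation embeds $H$ in $G$. The next lemma is well known; see~\cite{BG}.

\begin{lemma}\label{lem-param}
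The elements of $H^1(k,M_t)$ correspond bijectively to the pairs consisting of an isometry class of ternary spaces and an $H(k)$-orbit of elements $T\in Z(k)$ with $t(T)=t$. The stabiliser of $T$ is $M_t(k)$.
\end{lemma}
\begin{proof}
The operator $T$ makes $W$ a free $k[\theta]$-module of rank one. The nondegenerate forms on $k[\theta]$ for which $\theta$ is self-adjoint are
\[
\langle u,u'\rangle_\xi=\mathrm{Tr}\big(\xi uu'/(3\theta^2+A)\big),\qquad \xi\in k[\theta]^\times,
\]
and this form has determinant $-\mathrm N(\xi)$. Module automorphisms multiply $\xi$ by squares, and $\mathrm O(W)=\pm\SO(W)$.
\end{proof}

Suppose that $W$ is isotropic. Then $H=\PGL_2$, and restricting $\langle w,Tw\rangle$ to the conic $\langle w,w\rangle=0$ identifies $V$ with the space of binary quartic forms $a_0x^4+a_1x^3y+\dots+a_4y^4$. We scale this identification so that $q=-I/3$ and $t=-J/27$, where $I=12a_0a_4-3a_1a_3+a_2^2$ and $J$ are the invariants of~\cite{BS}. Over $\Z[1/6]$, the integral quartics are the operators preserving the standard unimodular lattice, and the traceless part of $T^2$ is a unit multiple of the Hessian of $T$.

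We call $T\in V(k)$ \emph{reducible} if $W$ is isotropic over $k$ and the quartic has a linear factor over $k$. Otherwise we call $T$ \emph{irreducible}. The reducible elements of $Z(k)$ above $t$ form one orbit, which corresponds to the trivial class and is represented by
\[
\kappa(t)=x^3y+Axy^3+ty^4.
\]

\subsection{Local conditions}

Let $p\notin S$, let $t\in\Z_p$ with $P(t)\ne0$, and put $\O_t=\Z_p[\theta]$. Let $L_p^\circ(t)\subset H^1(\Q_p,M_t)$ be the subgroup of classes represented by units of $\O_t$. For such a unit $\xi$, the lattice $\O_t$ is unimodular. Hence the corresponding ternary space is isotropic, and the orbit contains an integral quartic. If $v_p(P(t))\le1$, then $\O_t$ is the maximal order and $\#L_p^\circ(t)=\#M_t(\Q_p)$.

Given a nonzero integer $d$, let $L_p(t)$ be the image of the Kummer map of $E^d_t$ over $\Q_p$. Since $p$ is odd, $\#L_p(t)=\#M_t(\Q_p)$. If $p\nmid dP(t)$, then $L_p(t)=L_p^\circ(t)$.

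\begin{lemma}\label{lem-const}
Suppose that $v_p(P(t))=1$ and $t'\equiv t\pmod{p^n}$, where $n$ exceeds a constant independent of $p$ and $d$. Then $f_{t'}$ has a root $\theta'\equiv\theta\pmod{p^{n-1}\O_t}$. The resulting identification $\O_{t'}=\Z_p[\theta']=\O_t$ carries $L_p(t')$ to $L_p(t)$.
\end{lemma}
\begin{proof}
Since $3\theta^2+A$ divides $p$ in $\O_t$, Hensel's lemma gives $\theta'$, and Nakayama's lemma gives $\Z_p[\theta']=\O_t$. Let $e_i,e_i'\in\overline\Q_p$ be the corresponding conjugates of $e(\theta),e(\theta')$. Then $v_p(e_i-e_i')\ge n-1$, while $v_p(e_i-e_j)\le C$ for $i\ne j$.

Every class in $L_p(t)$ comes from a point $(x,y)$ with $y\ne0$. At most one $i$ satisfies $v_p(x-e_i)>C$. If there is one, then it is Galois-invariant, and we put $x'=x+e_i'-e_i\in\Q_p$. Otherwise put $x'=x$. In either case every ratio $(x'-e_j')/(x-e_j)$ is a principal unit, so $(x'-e(\theta'))/(x-e(\theta))$ is a square. Taking norms shows that $x'$ is the abscissa of a point of $E^d_{t'}(\Q_p)$, and this point has the same class. The reverse inclusion follows by symmetry.
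\end{proof}

\section{Equidistribution of closed orbits}\label{sec-equi}

In this section, we prove an equidistribution result with polynomial dependence on the rational structure and on the level. We work with the isotropic ternary space over $\R$ and fix a Euclidean norm on $V(\R)$. We write $G^0$ and $H^0$ for the identity components of $G(\R)$ and $H(\R)$, and $\lambda_i(\Lambda)$ for the successive minima of a lattice $\Lambda$.

\subsection{Notation and setup}

Let $\mathcal X=(\SL_5(\Z)\backslash\SL_5(\R))^7$ be the space of $7$-tuples of lattices in $V(\R)$, each taken up to scaling. Embed $H^0\subset G(\R)$ diagonally in $\SL_5(\R)^7$. As $V$ is an irreducible representation of $H$, the Lie algebra $\mathfrak h$ has trivial centraliser in $\mathfrak{sl}_5^7$. We may therefore use the following result.

\begin{theorem}[{\cite[Theorem 1.3]{EMV}}]\label{thm-emv}
There are $\delta,B_0>0$ and a Sobolev norm $\mathcal S$ with the following property. Let $\mu$ be the invariant probability measure on a closed orbit $xH^0\subset\mathcal X$, and let $B\ge B_0$. Then there is a subgroup $H^0\subset D\subset\SL_5(\R)^7$ such that $xD$ is closed, has volume at most $B$, and its invariant probability measure $\mu_D$ satisfies $|\mu(f)-\mu_D(f)|\le B^{-\delta}\mathcal S(f)$ for all $f\in C_c^\infty(\mathcal X)$.
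\end{theorem}

Here $\mathcal S$ is an $L^2$-norm of the derivatives up to a fixed order, weighted by a function that is polynomially bounded in the reciprocals of the first minima. We write $\|f\|$ for the largest supremum norm of a derivative of $f$ up to that order. We use two further facts proved in~\cite{EMV} under the same hypotheses. There are only finitely many intermediate subgroups $D$, and there is a compact subset of $\mathcal X$ to which every $\mu$ gives mass at least $3/4$.

For $R\ge1$, fix a smooth function $\chi_R$ on the space of all lattices in $V(\R)$, with values in $[0,1]$, which vanishes when $\lambda_1\le1/R$ and equals $1$ when $\lambda_1\ge2/R$. By convolving an indicator function with a fixed bump function, we may arrange that $\|\chi_R\|\ll1$.

\subsection{Dependence on the lattice and the level}

\begin{proposition}\label{prop-equi}
Let $R$ be sufficiently large. Let $\Lambda\subset V(\R)$ be a lattice of covolume at most $R$ on which $3q$ is integer-valued, and let $N\le R$ be a positive integer. Let $\Gamma\subset G^0$ consist of the elements that preserve $\Lambda$ and act trivially on $\Lambda/N\Lambda$. Put $Y=\Gamma\backslash G^0$, with invariant probability measure $\mu_Y$. Let $\mu$ be the invariant probability measure on a closed $H^0$-orbit in $Y$ of volume at least $B$. Then
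\[
|\mu(f)-\mu_Y(f)|\ll R^CB^{-\delta}\|f\|
\]
for every smooth $f$ supported on $\{\Gamma g:\lambda_1(g^{-1}\Lambda)\ge1/R\}$.
\end{proposition}
\begin{proof}
We may assume that $B$ exceeds any fixed power of $R$. Let $v_1,\dots,v_5$ be a basis of $\Lambda$, and let $v_6$ be their sum. Put $\Lambda_0=\Lambda$ and $\Lambda_i=\Z v_i+N\Lambda$ for $1\le i\le6$. An element of $G(\R)$ preserving all seven lattices acts on $\Lambda/N\Lambda$ by a scalar $c$. Its determinant gives $c^5=1$, and its preservation of a primitive multiple of $q$ gives $c^2=1$. Thus $c=1$, and $\Gamma g\mapsto(g^{-1}\Lambda_i)_i$ embeds $Y$ in $\mathcal X$. The orbit $Y'=YG(\R)$ consists of one or two $G^0$-orbits.

Let $\varepsilon=R^{-C}$ with $C$ large. We claim that
\begin{equation}\label{eq-sep}
y\in Y,\quad\lambda_1(y)>1/(2R),\quad yg\in Y',\quad\mathrm{dist}(g,1)\le10\varepsilon\quad\Longrightarrow\quad g\in G^0.
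\end{equation}
Indeed, write $y=(\Lambda_i')_i$ and $g=(g_i)_i$; here $\lambda_1(y)$ means $\lambda_1(\Lambda_0')$. Each $\Lambda_i'$ has a basis of vectors of length $R^{O(1)}$. The Gram matrices of $6q$ on such a basis of $\Lambda_0'$ and on its image under $g_0^{-1}$ are integral and differ by less than $1$. They are therefore equal, so $g_0\in G^0$. If $w$ is one of the basis vectors of $\Lambda_i'$, then $g_i^{-1}w$ and $g_0^{-1}w$ both lie in $g_0^{-1}\Lambda_0'$, and they differ by less than its first minimum. Hence $g_i=g_0$, proving~\eqref{eq-sep}.

Let $\mathfrak r$ be a complement to $\mathfrak g$ in $\mathfrak{sl}_5^7$, and let $\phi$ be a bump function supported in its unit ball with $\phi(0)=1$. Put
\[
\tilde f(y\exp w)=f(y)\phi(w/\varepsilon^2)\qquad(y\in Y,\ \lambda_1(y)>1/(2R),\ w\in\mathfrak r,\ |w|<\varepsilon^2),
\]
and put $\tilde f=0$ elsewhere. By~\eqref{eq-sep}, the map $(y,w)\mapsto y\exp w$ is an open embedding on this domain. So $\tilde f$ is smooth, and $\mathcal S(\tilde f)\ll R^C\|f\|$. Moreover, $\tilde f$ equals $f$ on $Y$ and vanishes on $Y'\smallsetminus Y$. Since $\Lambda$ has covolume $\gg1$, the function $f_0(\Gamma g)=\chi_R(g^{-1}\Lambda)$ satisfies $\mu(f_0)\ge3/4$.

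Apply Theorem~\ref{thm-emv} with a small constant multiple of $B$ in place of $B$. The volume bound shows that $\mathrm{Lie}(D)\ne\mathfrak h$. Suppose that $\mathrm{Lie}(D)\not\subset\mathfrak g$. As there are finitely many $D$, we can find $s\in D$ within $\varepsilon$ of $1$ and at distance $\gg\varepsilon$ from $G^0$. By~\eqref{eq-sep}, the function $x\mapsto\tilde f_0(xs)$ vanishes on $Y$. It has the same $\mu_D$-integral as $\tilde f_0$, so $3/4\le\mu(f_0)\ll R^CB^{-\delta}$, a contradiction.

Since $\mathfrak g/\mathfrak h\cong\mathrm{Sym}^6$ is irreducible, it follows that $\mathrm{Lie}(D)=\mathfrak g$. The normaliser of $G^0$ in $\SL_5(\R)^7$ is $G(\R)$, so the $D$-orbit is $Y$ or $Y'$. If it were not $Y$, we would have $\mu_D(\tilde f_0)\le1/2$, again a contradiction. Thus $\mu_D=\mu_Y$, and Theorem~\ref{thm-emv} applied to $\tilde f$ gives the proposition.
\end{proof}

\section{Cutting off the cusp}\label{sec-cusp}

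In this section, we define the lattices in which we count, and we bound the number of irreducible points in those that have a short vector.

Let $\eta>0$ be a small constant, to be chosen in \S\ref{sec-count}. Let $X$ be large, and put $z=X^\eta$. We write $\alpha\lsim\beta$ if $\alpha\ll_\eta z^C\beta$ with $C$ independent of $\eta$. In particular, $\log X\lsim1$, and a nonzero integer of size $X^{O(1)}$ has $\lsim1$ divisors. Let $\B$ be the set of integers in $[X/z,X]$ whose squarefull part is at most $z$. Put $\psi(n)=\#\P^1(\Z/n\Z)=n\prod_{p\mid n}(1+1/p)$.

\subsection{Lattices attached to a denominator}

Let $m\le z$ be squarefree with no prime factor in $S$. Call a ternary space $W$ over $\Q$ \emph{$m$-admissible} if it is isotropic over $\R$ and over $\Q_p$ for all $p\nmid m$. Fix such a $W$ and a maximal integral lattice $L\subset W$. For $p\ge5$, put $\Lambda_p=V(\Q_p)\cap\End(L_p)$. At each place where $W$ is isotropic, identify $V$ with the space of binary quartics, in such a way that $\Lambda_p$ consists of the integral quartics; for $p=2,3$ this defines $\Lambda_p$. If $W$ is isotropic over $\Q$, we use one global identification.

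For $b$ prime to $m$, put $\Lambda_{b,p}=\Lambda_p$ if $p\nmid b$, and otherwise put
\[
\Lambda_{b,p}=\{a_0\in b\Z_p,\ \ a_1,a_2,a_3\in\Z_p,\ \ a_4\in b^{-1}\Z_p\}.
\]
For $p\nmid m$, this lattice has three properties. It contains $\kappa(t)$ for every $t\in b^{-1}\Z_p$. It is the image of $\Lambda_p$ under $\mathrm{diag}(b,1,1,1,b^{-1})\in G(\Q_p)$. Finally, it is preserved by the subgroup $K_{b,p}\subset\PGL_2(\Z_p)$, of index $\psi(p^{v_p(b)})$, which fixes the linear form $y$ up to scalars modulo $b$.

For $g\in G(\A)$, put
\[
\Lambda_b(g)=g_\infty^{-1}\Big(V(\Q)\cap\prod_pg_p\Lambda_{b,p}\Big)\subset V(\R).
\]
The form $3q$ is integer-valued on this lattice. Its covolume is $O(m)$ whatever $b$ is, because the discriminant of $q$ on $\Lambda_p$ has valuation $2$ when $W$ is anisotropic at $p$. We call $g_\infty^{-1}T$ irreducible if $T\in V(\Q)$ is. Let $\mu_H$ and $\mu_G$ be the invariant probability measures on $[H]=H(\Q)\backslash H(\A)$ and $[G]=G(\Q)\backslash G(\A)$.

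\begin{theorem}\label{thm-cusp}
Let $\mathcal N_b(h)$ be the number of irreducible vectors of norm at most $z$ in $m^{-1}\Lambda_b(h)$. For $0<\lambda\le z^{-5}$, we have
\[
\sum_{b\in\B,\ (b,m)=1}\ \int_{h\in[H],\ \lambda_1(\Lambda_b(h))\le\lambda}\mathcal N_b(h)\,d\mu_H(h)\lsim\lambda X.
\]
\end{theorem}

We begin with two reductions. Let $n$ be the product of the primes $p\ge5$ with $v_p(b)=1$. Then $b/n\le6z$ and $(b/n)\Lambda_b(h)\subset\Lambda_n(h)$. We may therefore replace $b$ by a squarefree $n\in[X/(6z^2),X]$ prime to $6m$, replace $\lambda$ by $6z\lambda$, and count the irreducible vectors of norm at most $r=6z^3$ in $\Lambda_n(h)$. Denote this count for a lattice $\Lambda$ by $\mathcal N(\Lambda)$. Note that $\lambda r$ is still small.

Next, the translates of $(\Lambda_{n,p})_p$ under $\prod_{p\mid n}\PGL_2(\Z_p)$ are indexed by the linear forms $\ell\in\P^1(\Z/n\Z)$. They give lattices $\Lambda_{n,\ell}(h)$. We have $n\Lambda_{n,\ell}(h)\subset\Lambda_1(h)$, and modulo each $p\mid n$ the elements of this sublattice are multiples of $\ell^4$. As $\mu_H$ is invariant and $X\lsim\psi(n)$, it suffices to prove that
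\begin{equation}\label{eq-cusp}
\int_{[H]}\ \sum_{(n,\ell):\ \lambda_1(\Lambda_{n,\ell}(h))\le\lambda}\mathcal N(\Lambda_{n,\ell}(h))\,d\mu_H(h)\lsim\lambda X^2.
\end{equation}

\subsection{The case where $W$ is isotropic over $\Q$}

Here we may integrate over $h\in\SL_2(\Z)\backslash\SL_2(\R)$. Let $U$ be the space of binary cubic forms, with its invariant symplectic form $\omega$. The Jacobian covariant identifies the kernel of $\omega\colon\wedge^2U\to\Q$ with $V$, and $\mathrm{Sp}(U)$ acts on $V$ through $G$. The element $\mathrm{diag}(n^{1/2},n^{1/2},n^{-1/2},n^{-1/2})$ acts as $\mathrm{diag}(n,1,1,1,n^{-1})$. Let $U_{n,\ell}$ be the lattice of integral cubics divisible by $\ell^2$ modulo $n$. Then a single element of $\mathrm{Sp}(U)(\R)$ carries $V(\Z)$ to $\Lambda=\Lambda_{n,\ell}(h)$ and carries $U(\Z)$ to $U'=n^{-1/2}h^{-1}U_{n,\ell}$.

Let $F_1,\dots,F_4$ attain the successive minima $\nu_1\le\dots\le\nu_4$ of $U'$. By symplectic duality, $\nu_3\asymp\nu_2^{-1}$ and $\nu_4\asymp\nu_1^{-1}$. The lattice $\wedge^2U'$ has minima $\asymp\nu_i\nu_j$, and it agrees with $\Lambda\oplus\Z$ up to bounded index. So the first three minima of $\Lambda$ are $\asymp\nu_1\nu_2$, $\nu_1/\nu_2$ and $1$. When $\lambda_1(\Lambda)\le\lambda$, we conclude that
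\begin{equation}\label{eq-min}
\nu_1^2\le\nu_1\nu_2\ll\lambda,\qquad\mathcal N(\Lambda)\lsim\nu_1^{-2}.
\end{equation}

\begin{lemma}\label{lem-cubic}
If $\lambda_1(\Lambda)\le\lambda$ and $\mathcal N(\Lambda)\ne0$, then $U'$ contains a cubic of nonzero discriminant and of norm $\lsim\nu_1$.
\end{lemma}
\begin{proof}
Let $T\in\Lambda$ be irreducible of norm at most $r$. If $\nu_i\nu_jr$ is sufficiently small, then $\omega(F_i,F_j)=0$ and $F_i\wedge F_j\in V(\R)$ is orthogonal to $T$, since both pairings take rational values with bounded denominator. This applies to $F_1\wedge F_2$. For a linear form $l$, the cubics divisible by $l^2$ form a Lagrangian plane $\Pi_l$, and $\wedge^2\Pi_l$ is spanned by $l^4$. A quartic is orthogonal to $l^4$ exactly when it is divisible by $l$. Thus $T$ is not orthogonal to $\wedge^2\Pi_l$ when $hl$ is rational.

Let $C'$ be a large constant, and suppose first that $\nu_2\le C'r\nu_1$. If the discriminant vanished on the span of $F_1$ and $F_2$, then by Bertini's theorem this span would be a plane $\Pi_l$ with $hl$ rational, which is impossible. So one of the cubics $F_1+iF_2$ with $0\le i\le4$ has nonzero discriminant.

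If $\nu_2>C'r\nu_1$, then $\nu_1\nu_3r$ is small as well. Hence $F_1^\perp$ is spanned by $F_1,F_2,F_3$, and $T$ is orthogonal to $F_1\wedge F_1^\perp$. If $F_1$ had a repeated factor $l$, then $hl$ would be rational and $F_1\in\Pi_l\subset F_1^\perp$, which is again impossible. So $\Disc(F_1)\ne0$.
\end{proof}

For all $Y>0$, we have Davenport's bound
\begin{equation}\label{eq-dav}
\int\#\{F\in U(\Z):\Disc(F)\ne0,\ \|h^{-1}F\|\le Y\}\,dh\ll Y^4.
\end{equation}
Indeed, at the point of a Siegel set with torus parameter $s\gg1$, the four coefficients of $F$ are $\ll Ys^{-3},Ys^{-1},Ys,Ys^3$. The first two cannot both vanish, so $s\ll Y$. There are then $O(Y^4+Y^3s^3)$ forms, and the measure is $s^{-3}ds$.

Let $F\in U(\Z)$ have content $c$ and nonzero discriminant of size $X^{O(1)}$. If $F\in U_{n,\ell}$, then $n\mid\Disc(F)$, and $\ell$ is determined modulo every $p\mid n$ with $p\nmid c$. So $F$ lies in $\lsim c$ of the lattices $U_{n,\ell}$. We apply Lemma~\ref{lem-cubic} and~\eqref{eq-dav}. The number of pairs $(n,\ell)$ that contribute to~\eqref{eq-cusp} and have $\nu_1\asymp\nu$ is, on average over $h$,
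\[
\lsim\sum_{c\ge1}c\,(\nu X^{1/2}/c)^4\ll\nu^4X^2.
\]
By~\eqref{eq-min}, these pairs contribute $\lsim\nu^2X^2$. Summing over dyadic $\nu\ll\lambda^{1/2}$ proves~\eqref{eq-cusp} in this case.

\subsection{The case where $W$ is anisotropic over $\Q$}

Diagonalising $W$ shows that $q$ is similar to the orthogonal sum of $\langle3\rangle$ and the norm form of the quaternion division algebra attached to $W$. Hence $V(\Q)$ has no totally isotropic plane. For the lattices in~\eqref{eq-cusp}, it follows that $\lambda_2\gg1$, so that $\mathcal N(\Lambda)\lsim\lambda_1^{-1}$. Their shortest vectors are isotropic, since $3q$ is integral. By dyadic summation, it suffices to prove for each $h$ and all $0<\lambda\le1$ that
\begin{equation}\label{eq-iso}
\#\{(n,\ell):\Lambda_{n,\ell}(h)\text{ has a nonzero isotropic vector of norm}\le\lambda\}\lsim\lambda^3X^2.
\end{equation}
We need a packing lemma and a covering lemma.

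\begin{lemma}\label{lem-pack}
Let $\Lambda\subset V(\R)$ be a lattice with no totally isotropic plane on which $q$ is integer-valued. Then the isotropic vectors of $\Lambda$ in any $G(\R)$-translate of the ball $\|T\|\le Y$ lie on $O(1+Y^3)$ lines through the origin.
\end{lemma}
\begin{proof}
After translating $\Lambda$, we may work with the ball itself. Non-proportional isotropic vectors $u,u'\in\Lambda$ have $|q(u-u')|\ge1$. The corresponding unit vectors then satisfy $\|\hat u-\hat u'\|^2\gg|q(\hat u-\hat u')|\ge Y^{-2}$. They lie on a fixed compact manifold of dimension three.
\end{proof}

\begin{lemma}\label{lem-cover}
Let $v$ be a place of $\Q$, and let $\sigma\in\Q_v^\times$ with $|\sigma|\ll1$. The isotropic quartics $u$ over $\Q_v$ with $\|u\|\asymp1$ and $\|u^2\|\ll|\sigma|$ are covered by $O(|\sigma|^{-1})$ translates under $\PGL_2(\Q_v)$ of the box
\[
|a_0|\ll|\sigma|^2,\qquad|a_1|,|a_2|,|a_3|\ll|\sigma|,\qquad|a_4|\ll1.
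\]
Here $u^2$ is the square of the operator $u$. If $v=p\ge5$, $\|u\|=1$ and $\|u^2\|\le|\sigma|\le1$, then the constants defining the box may be taken to be $1$.
\end{lemma}
\begin{proof}
After one of five fixed substitutions, we have $|a_4|\asymp1$. A substitution $y\mapsto y+sx$ with $|s|\ll1$ then gives $a_3=0$. Two coefficients of the Hessian are now $8a_2a_4$ and $24a_1a_4$, up to a common factor in $\Z[1/6]^\times$. So $|a_1|,|a_2|\ll|\sigma|$, and $I=0$ gives $|a_0|\ll|\sigma|^2$. The box conditions continue to hold if $s$ is changed by at most $|\sigma|$, so $O(|\sigma|^{-1})$ values of $s$ suffice.
\end{proof}

Fix $h$, and let $u\in\Lambda_1(h)$ be primitive and isotropic. As $W$ is anisotropic, $u$ is not nilpotent. So $u^3=\det u$ is a nonzero element of $\frac1{27}\Z$, and in particular $\|u\|\gg1$. The operator $u^2$ is again traceless and isotropic. Write
\[
u^2=s(u)\,u^*,
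\]
where $u^*\in\Lambda_1(h)$ is primitive and $s(u)>0$ is rational with bounded denominator. Then $u^{**}=\pm u$.

Let $s'(u)$ be the part of the numerator of $s(u)$ supported on the primes where $W$ is isotropic. At any other prime, there is $w\in L_p$ with $uw\notin pL_p$ (after translating by $h_p$). Then $\langle w,u^2w\rangle=\langle uw,uw\rangle$ has valuation at most $1$, so $v_p(s(u))\le1$. Hence $s(u)\lsim s'(u)\ll s(u)$.

\begin{lemma}\label{lem-switch}
For $Y_0,Y_1\le X^{O(1)}$, the number of $u$ with $\|u\|\le Y_0$ and $\|u^*\|\le Y_1$ is $\lsim Y_0Y_1$.
\end{lemma}
\begin{proof}
By dyadic summation and symmetry, we may assume that $\|u\|\asymp Y_0$, $\|u^*\|\asymp Y_1$ and $Y_0\le Y_1$. There are $O(Y_0^2/Y_1)$ possible values of $s=s(u)$. Fix one, and put $\sigma=sY_1/Y_0^2\ll1$.

By Lemma~\ref{lem-cover} at the primes dividing $s'$, the vector $u$ lies in one of $\lsim s$ lattices, on each of which a fixed multiple of $q/s'^2$ is integer-valued. By the same lemma at infinity, applied to $u/Y_0$, it lies in one of $O(\sigma^{-1})$ translates under $G(\R)$ of a ball of radius $O(\sigma Y_0)$. By Lemma~\ref{lem-pack}, each lattice and ball contribute $\ll1+(\sigma Y_0/s')^3\lsim(Y_1/Y_0)^3$ primitive vectors. Since $s/\sigma=Y_0^2/Y_1$, the total is $\lsim(Y_0^2/Y_1)^2(Y_1/Y_0)^3=Y_0Y_1$.
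\end{proof}

Now let $w\in\Lambda_{n,\ell}(h)$ be as in~\eqref{eq-iso}, and write $nw=cu$ with $u\in\Lambda_1(h)$ primitive and $c$ a positive integer. Then $\|u\|\le\lambda X/c$, so $c\ll X$. At each $p\mid n$ with $p\nmid c$, the quartic $u$ reduces to a nonzero multiple of $\ell^4$. This determines $\ell$ modulo $p$, and it forces $p\mid s'(u)$. Thus $n\mid cs'(u)$, and a given pair $(c,u)$ arises from $\lsim c$ pairs $(n,\ell)$. Moreover, $\|u^*\|\ll\|u\|^2/s(u)\lsim\lambda^2X/c$. By Lemma~\ref{lem-switch}, the left side of~\eqref{eq-iso} is
\[
\lsim\sum_{c\ll X}c\cdot\frac{\lambda X}{c}\cdot\frac{\lambda^2X}{c}\lsim\lambda^3X^2.
\]
This completes the proof of Theorem~\ref{thm-cusp}.\qed

\section{Counting classes with prescribed local conditions}\label{sec-count}

Choose a nonzero integer $d_b$ for each $b\ge1$. When working with the denominator $b$, we define $L_p(t)$ using the twist $d=d_b$. All estimates below are uniform in these choices.

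Let $1\le y\le z$. For $t=a/b$ with $P(t)\ne0$, let $m_y(t)$ be the product of the primes $p\le y$ with $p\notin S$, $p\nmid b$ and $v_p(P(t))=1$. Let $\Sigma_y(t)\subset H^1(\Q,M_t)$ be the group of classes that
\begin{itemize}
\item are trivial at infinity, at the primes of $S$, and at the primes dividing $b$;
\item lie in $L_p(t)$ for $p\mid m_y(t)$, and in $L_p^\circ(t)$ for all remaining $p$.
\end{itemize}
The goal of this section is the following result.

\begin{theorem}\label{thm-count}
Let $\eta$ be sufficiently small. The sum of $\#\Sigma_y(t)$ over all $t=a/b$ with $|a|\le X$, $b\in\B$, $P(t)\ne0$, $f_t$ irreducible and $m_y(t)\le z$ is $O(X^2)$, uniformly in $y$.
\end{theorem}

\subsection{Evaluating the local masses}

For isotropic $W$, choose invariant volume forms $\omega_H$ and $\omega_Z$ over $\Q$ such that $(h,t)\mapsto h\kappa(t)$ pulls $\omega_Z$ back to $\omega_H\wedge dt$. This is possible because the Jacobian is constant (see~\cite[\S3.4]{BS}). These forms descend to every ternary space, and they define measures at all places. Put $\Orb(\Phi,T)=\int_{H(\Q_v)}\Phi(hT)\,dh$. By Lemma~\ref{lem-param},
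\begin{equation}\label{eq-jac}
\int_{Z(\Q_v)}\Phi=\int_{t\in\Q_v}\frac1{\#M_t(\Q_v)}\sum_{T}\Orb(\Phi,T)\,dt,
\end{equation}
where $T$ runs over representatives of the orbits above $t$. At a prime $p\notin S$ where $W$ is isotropic, both $\PGL_2(\Z_p)$ and $Z(\Q_p)\cap\Lambda_p$ have volume $1+O(p^{-2})$. At a prime $p\notin S$ where $W$ is anisotropic, $H(\Q_p)$ preserves $\Lambda_p$ and has volume $\asymp p^{-1}$.

Fix $b\in\B$, a squarefree $m\le z$ prime to $b$ and to $S$, and an $m$-admissible space $W$. We define a function $\Phi=\prod_v\Phi_v$ on $Z(\A)$ as follows.

\emph{The infinite place.} Put $\tau=X/b\in[1,z]$. For $|t|\le\tau$, a diagonal element moves $\kappa(t)$ to a quartic of norm $O(\tau^{1/3})$. So there is a fixed $\phi\in C_c^\infty(V(\R))$, with $\phi\ge0$, such that $\Phi_\infty(T)=\phi(\tau^{-1/3}T)$ satisfies $\Orb(\Phi_\infty,\kappa(t))\ge1$ for $|t|\le\tau$. As $Z$ is a quadric in five variables, $\int\Phi_\infty\ll\tau$.

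\emph{Primes $p\nmid m$.} Put $\Phi_p=1_{\Lambda_{b,p}}/\Vol(K_{b,p})$. Then $\Orb(\Phi_p,T)\ge1$ whenever the orbit of $T$ meets $\Lambda_{b,p}$. Since $\omega_Z$ is $G$-invariant, $\prod_{p\nmid m}\int\Phi_p\ll\psi(b)$.

For $p\notin S$ with $p\nmid bm$, let $\gamma(p)$ be the proportion of $\int\Phi_p$ on which $v_p(P(t(T)))=1$. By~\eqref{eq-jac} and the properties of $L_p^\circ$, the loci where this valuation is $0$ and $1$ have masses at least $1-\varrho(p)/p$ and $\varrho(p)(p-1)/p^2$ respectively. The total mass is $1+O(p^{-2})$, so
\begin{equation}\label{eq-gamma}
\gamma(p)=\varrho(p)/p+O(p^{-2}).
\end{equation}

\emph{Primes $p\mid m$.} Let $w_p$ be the indicator function of the set of $T\in Z(\Q_p)$ such that $t=t(T)$ lies in $\Z_p$, $v_p(P(t))=1$, and the class of $T$ lies in $L_p(t)$. Put $\Omega=p^{-1}\Lambda_p$. Let $\Phi_p(T)=1/\Orb(1_\Omega,T)$ if $T\in\Omega$ and $w_p(T)=1$, and let $\Phi_p(T)=0$ otherwise.

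\begin{lemma}\label{lem-local}
Let $p\mid m$. Then $\Orb(\Phi_p,\cdot)=w_p$ and $\Phi_p\ll p$, and $\Phi_p(T)$ depends only on $T$ modulo $p^C\Lambda_p$. The sum of $\int\Phi_p$ over the two ternary spaces over $\Q_p$ is at most $\varrho(p)/p$.
\end{lemma}
\begin{proof}
If $v_p(P(t))=1$, every class has a representative $\xi\in\O_t$ dividing $p$. A maximal integral lattice containing $\O_t$ then lies in the dual lattice $\xi^{-1}\O_t$, so it is preserved by $p\theta$. Maximal lattices are conjugate under $H(\Q_p)$, so every orbit above $t$ meets $\Omega$. This proves the first assertion. The second holds because the stabiliser of $\Lambda_p$ has volume $\gg p^{-1}$. The last follows from~\eqref{eq-jac}, since $\#L_p(t)=\#M_t(\Q_p)$.

It remains to prove local constancy. Let $T,T'\in Z(\Q_p)\cap\Omega$ be congruent modulo $p^n\Lambda_p$, with invariants $t,t'$, and suppose that $t\in\Z_p$ and $v_p(P(t))=1$. Write $\approx$ for congruence modulo $p^{n-O(1)}$. By Lemma~\ref{lem-const}, we have $\theta'=\pi(\theta)$ and $\theta=\pi'(\theta')$ for polynomials $\pi,\pi'\approx x$ of degree at most two. The operator $T''=\pi(T)\approx T$ lies in $Z(\Q_p)$ above $t'$. Its class is that of $T$ multiplied by the square $(3\theta'^2+A)/(3\theta^2+A)$, so $w_p(T'')=w_p(T)$. Using $\pi$ and $\pi'$, we also see that $hT\in\Omega$ if and only if $hT''\in\Omega$. Thus $\Phi_p(T'')=\Phi_p(T)$.

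Finally, $T'$ and $T''$ lie in the same orbit. Indeed, they have the same characteristic polynomial, so
\[
g=(T'^2+T'T''+T''^2+A)(3T''^2+A)^{-1}\approx1
\]
satisfies $T'g=gT''$. If $g^\dagger$ is its adjoint, then $g^\dagger g\approx1$ commutes with $T''$. Therefore $g(g^\dagger g)^{-1/2}$, defined by the binomial series, lies in $H(\Q_p)$ and conjugates $T''$ to $T'$.
\end{proof}

An $m$-admissible space is determined by its localisations at the primes dividing $m$. Hence
\begin{equation}\label{eq-mass}
\sum_W\int_{Z(\A)}\Phi\ll X\,\frac{\psi(b)}b\,\frac{\varrho(m)}m,\qquad\sup\Phi\lsim X.
\end{equation}

\subsection{Counting in the main body}

Let $n\le z$ be squarefree and prime to $bm$ and to $S$. Let $1_n(t)$ be the indicator function of the condition that $v_p(P(t))=1$ for all $p\mid n$. Define functions on $[G]$ by
\[
\Theta_n(g)=\sum_{T\in Z(\Q)}1_n(t(T))\,\Phi(g^{-1}T),\qquad\chi(g)=\chi_R(\Lambda_b(g)).
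\]
Siegel's mean value formula for a quadratic form in five variables~\cite{Weil} states that $\int_{[G]}\sum_{T\in Z(\Q)}\Psi(g^{-1}T)\,d\mu_G=\int_{Z(\A)}\Psi$ for $\Psi\ge0$. Extending $\gamma$ multiplicatively, we obtain
\begin{equation}\label{eq-siegel}
\mu_G(\Theta_n)=\gamma(n)\int_{Z(\A)}\Phi.
\end{equation}

\begin{proposition}\label{prop-body}
Let $\eta$ be sufficiently small, and let $R$ exceed a sufficiently large power of $z$. Then
\[
\mu_H(\chi\Theta_n)=\mu_G(\chi\Theta_n)+O(R^CX^{1-\delta/2}).
\]
\end{proposition}
\begin{proof}
Put $N=(mn)^C\le R$. Let $K$ be the group of finite adelic points of $G$ that preserve each $\Lambda_{b,p}$ and act trivially on $\Lambda_{b,p}/N\Lambda_{b,p}$. By Lemma~\ref{lem-local}, $\chi\Theta_n$ is a function on $[G]/K$. On its support, the sum defining $\Theta_n$ has $O(R^C)$ nonzero terms, so $\|\chi\Theta_n\|\ll R^CX$. Each $G^0$-orbit in $[G]/K$ is a space $Y$ as in Proposition~\ref{prop-equi}.

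The half-turns generate $H$ over any field, and a half-turn has the same spinor norm on $W$ as on $V$. So the spinor norm of $G$ restricts to that of $H$. The latter is the reduced norm of an indefinite quaternion algebra, and it is surjective on both rational and adelic points. By strong approximation, the $G^0$-orbits in $[G]/K$ are the fibres of the spinor norm map to $\A^\times/\Q^\times\A^{\times2}\mathrm{sn}(K)$. It follows that $\mu_H$ and $\mu_G$ give the same mass to each of them.

Put $K_H=K\cap H(\A)=\prod_pK_{H,p}$. In the same way, the $H^0$-orbits in $[H]/K_H$ have equal volumes and are indexed by $\A^\times/\Q^\times\A^{\times2}\mathrm{sn}(K_H)$. There are at most $N^2$ of them, since $\mathrm{sn}(K_{H,p})\supset\Z_p^\times$ for $p\nmid N$. Their total volume is $2/\Vol(K_H)$, as $H$ has Tamagawa number $2$. Each maps injectively to $[G]/K$, because $G(\Q)\cap H(\R)=H(\Q)$.

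For $p\mid b$, apply~\eqref{eq-jac} to $1_{\Lambda_{b,p}}$ and keep only the orbits of $\kappa(t)$ with $t\in b^{-1}\Z_p$. This gives $\Vol(K_{H,p})\ll p^{-v_p(b)}$. For $p\nmid b$, the group $K_{H,p}$ lies in $\PGL_2(\Z_p)$ or in the compact group $H(\Q_p)$. Hence $\Vol(K_H)\lsim X^{-1}$, and every $H^0$-orbit has volume at least $X^{1/2}$ when $\eta$ is small. Now apply Proposition~\ref{prop-equi} to each orbit.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-count}}

The trivial classes contribute $O(X^2)$. Fix $b$ and $m$, and let $\mathcal P$ be the set of primes $p\le y$ with $p\notin S$ and $p\nmid bm$. Call $T$ \emph{sifted} if $1_p(t(T))=0$ for every $p\in\mathcal P$.

Let $t=a/b$ be as in the theorem, with $m_y(t)=m$. A nontrivial class in $\Sigma_y(t)$ gives an $m$-admissible space and an orbit of sifted irreducible elements $T\in Z(\Q)$. The stabiliser $M_t(\Q)$ is trivial, and $\Orb(\Phi_v,T)\ge1$ at every place. By unfolding, the number of such classes, summed over $a$, is at most
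\begin{equation}\label{eq-unfold}
2\sum_W\int_{[H]}\ \sum_{T\text{ sifted, irreducible}}\Phi(h^{-1}T)\,d\mu_H(h).
\end{equation}
Insert $1=\chi+(1-\chi)$ in the integral. There are at most $z^2$ pairs $(m,W)$. By Theorem~\ref{thm-cusp} and~\eqref{eq-mass}, the terms with $1-\chi$ contribute $\lsim X^2/R$ after summing over $b$ and $m$.

For the terms with $\chi$, we drop irreducibility and use an upper-bound sieve~\cite[Chapter 6]{FI}. There are weights $|\beta_n|\le1$, supported on squarefree $n\le z$ composed of primes in $\mathcal P$, such that $\sum_n\beta_n1_n(t(T))$ majorises the indicator function of the sifted elements and
\[
\sum_n\beta_n\gamma(n)\ll\prod_{p\in\mathcal P}(1-\gamma(p)).
\]
In particular, $\sum_n\beta_n\Theta_n\ge0$. We may therefore apply Proposition~\ref{prop-body} to each $n$ and then discard $\chi$. By~\eqref{eq-gamma}, \eqref{eq-mass} and~\eqref{eq-siegel}, this part of~\eqref{eq-unfold} is
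\[
\ll X\,\frac{\psi(b)}b\cdot\frac{\varrho(m)}m\prod_{p\in\mathcal P}\Big(1-\frac{\varrho(p)}p\Big)+z^2R^CX^{1-\delta/2}.
\]
The quantities $\frac{\varrho(m)}m\prod_{p\in\mathcal P}(1-\varrho(p)/p)$ have sum at most $1$ as $m$ runs over the possible values of $m_y(t)$. Also $\sum_{b\le X}\psi(b)/b\ll X$. The total is thus
\[
\ll X^2+z^3R^CX^{2-\delta/2}+z^CR^{-1}X^2.
\]
Take $R=X^{\delta/(4C)}$, and then take $\eta$ sufficiently small.\qed

\section{Average ranks of elliptic curves}\label{sec-proofs}

In this section, we compare $\Sigma_y(t)$ with the Selmer group and deduce our main results. From now on, $\eta$ is fixed.

\subsection{Proof of Theorem~\ref{second}}

Theorem~\ref{second} is the case $d_b=1$ of the following result, since the finitely many omitted values of $t$ are harmless.

\begin{theorem}\label{thm-twist}
For $t=a/b$ with $P(t)\ne0$, put
\[
s(t)=\dim\Sel_2(E_t^{d_b})-2\,\#\{p:p\mid d_b,\ p\nmid b\}.
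\]
There is $c>0$ such that the number of $t$ with $\Ht(t)\le X$ and $s(t)\ge r$ is $O(e^{-cr}X^2)$, uniformly in $r$, $X$ and $(d_b)$.
\end{theorem}
\begin{proof}
The Selmer elements that are trivial at infinity and at the primes of $S$ and of bad reduction give unramified quadratic extensions of the factors of $\Q[\theta]$. The trivial bound for class numbers therefore gives $s(t)\ll\log(2X)$. So we may assume that $X$ and $r$ are large and that $r\ll\log X$. We may then discard the $O(X^2z^{-1/2})$ values of $t$ with $b\notin\B$, and the $O(X^{2/3})$ values for which $f_t$ is reducible.

Let $k\ge1$ be an integer, and put $y=z^{1/k}$. If $p\notin S$ and $3\nmid v_p(b)$, then $f_t$ is irreducible over $\Q_p$, so $H^1(\Q_p,M_t)=0$. The Kummer image at an odd prime has dimension at most $2$. Comparing local conditions, we find that
\[
s(t)\le\dim\Sigma_y(t)+2(\omega_1+\omega_2+\omega_3)+O(1).
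\]
Here $\omega_1$ counts the primes with $p^3\mid b$. Among the primes $p\notin S$ with $p\nmid b$, the number $\omega_2$ counts those with $p\le y$ and $p^2\mid P(t)$, and $\omega_3$ counts those with $p>y$ and $p\mid P(t)$. Since $b^{\deg P}P(t)$ is a nonzero integer of size $X^{O(1)}$, we have $\omega_3\ll k$.

We claim that each of the following conditions holds for only $O(2^{-k}X^2)$ of the remaining values of $t$:
\[
\text{(i) }\omega_1\ge k;\qquad\text{(ii) }\omega_2\ge k;\qquad\text{(iii) }m_y(t)>z;\qquad\text{(iv) }m_y(t)\le z\text{ and }\dim\Sigma_y(t)\ge k.
\]
For (iv), this follows from Theorem~\ref{thm-count}. For (i) and (ii), we sum the bounds $O(X^2n^{-3})$ and $O(X^2\varrho(n)n^{-2})$ over squarefree $n$ with $k$ prime factors. The second bound is valid because $n^2\le y^{2k}\le X$.

For (iii), we may assume that $y\ge2$. Let $B_p\in\{0,1\}$ be independent random variables of mean $\varrho(p)/p$, for $p\le y$ with $p\notin S$. Expanding the $k$th power of $\log m_y(t)$ involves only moduli up to $y^k\le X$. So for each $b$,
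\[
\sum_a\Big(\frac{\log m_y(t)}{\log y}\Big)^k\ll X\,\mathbb E\Big(\sum_pB_p\frac{\log p}{\log y}\Big)^k\le Xk!\prod_p\Big(1+\frac{\varrho(p)}p\big(p^{1/\log y}-1\big)\Big)\ll Xk!.
\]
Thus (iii) holds for $O(X^2k!/k^k)=O(2^{-k}X^2)$ values of $t$, proving the claim.

When none of (i)--(iv) holds, we have $s(t)<Ck$. Taking $k=\lfloor r/C\rfloor$ proves the theorem.
\end{proof}

\subsection{Proof of Theorem~\ref{first}}

Take $A=-3$ and
\[
E_t\colon y^2=x^3+3(t-2)x-(t-2)^2,\qquad\Delta=-432(t-2)^3(t+2),\qquad j=\frac{6912}{t+2}.
\]
If $\theta^3-3\theta+t=0$, then $t-2=-(\theta-1)^2(\theta+2)$, and so $(\theta-1)(\theta+2)$ is a root of the cubic defining $E_t$. Hence $E$ is a three-point family, normalised as in \S\ref{sec-param} with $P=27(t^2-4)$. The values $t\ne\pm2$ correspond to $j\ne0,1728$, and $\Ht(j)\asymp\Ht(t)$.

Let $p\ge5$. Twisting by whichever of $\pm p$ is $1$ modulo $4$ changes the valuation of the minimal discriminant only at $p$. This valuation increases if $v_p(t+2)>0$, since the reduction is then multiplicative. Otherwise the reduction is potentially good, the valuation is the least non-negative residue of $v_p(\Delta)$ modulo $12$, and twisting changes it by $6$. So the twist lowers the valuation exactly when $v_p(b)\equiv1\pmod3$, or when $v_p(t-2)$ is positive and congruent to $2$ or $3$ modulo $4$.

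Let $b_1$ be the product of the primes $p\ge5$ with $v_p(b)\equiv1\pmod3$. We have shown that every twist-minimal curve with invariant $j(E_t)$ is of the form $E_t^{d_0b_1n}$, where $d_0$ is a positive or negative divisor of $6$, and $n$ is a squarefree integer, determined by $t$, with $n^2\mid a-2b$. In particular, there are between one and eight such curves for each $j$, and $\asymp X^2$ with $\Ht(j)\le X$.

The curves with $n>Y$ number $O(X^2/Y)$. For each $d_0$ and each $n\le Y$, apply Theorem~\ref{thm-twist} with $d_b=d_0b_1n$. We may assume that $e^{2c}\le2$, so that the primes dividing $n$ cost a factor of at most $n$. The number of curves with $\dim\Sel_2\ge r$ is therefore $\ll X^2(Y^2e^{-cr}+Y^{-1})$. Taking $Y=e^{cr/3}$ proves the tail bound. As the rank is at most $\dim\Sel_2$, summing over $r$ bounds the average rank.\qed

\end{document}
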